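\documentclass[a4paper]{article}
\usepackage[width=16cm,height=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\pw}{\mathrm{pw}}
\newcommand{\ini}{\mathrm{in}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Two-Phase Darcy Flow as the Limit of a Stokes Problem\\ with Free Capillary Interfaces}
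\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the two-phase Darcy equations from a sharp-interface model for two immiscible viscous fluids in a three-dimensional periodic porous medium. Both fluids are connected. The interface between them does not touch the solid, and it moves freely under the action of the flow, surface tension and a wall potential (disjoining pressure). We assume that the periodicity cell admits a stable branch of capillary equilibria. Using a Hanzawa transformation and a contraction argument, we show that for small pore size $\e$ the free boundary problem has a unique solution on every time interval on which the limit problem has a smooth one.

Interface, velocity and pressure converge uniformly with rate $\e$, the last two outside an initial layer. The limit consists of two mass balances, two coupled Darcy laws and a monotone capillary pressure law. All of its coefficients are given by cell problems and depend on the saturation alone.
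\end{abstract}

\section{Introduction}

When two immiscible fluids, such as water and oil or brine and carbon dioxide, share the pores of a rock, their flow is described in practice by one Darcy law for each fluid and a relation between capillary pressure and saturation. This model goes back to Muskat and Meres \cite{MM} and Leverett \cite{Lev}. For a single fluid, Darcy's law has been a theorem since the work of Tartar \cite{Tar} and Allaire \cite{All}. For two fluids, its derivation from the pore scale is a long-standing problem. The pores now contain a free capillary interface, which determines the effective coefficients and is itself moved by the flow.

Here we give such a derivation for a fluid that wets the solid completely. We start from the two-phase Stokes equations with surface tension and a wall potential in a medium of period $\e$. We prove that the solutions exist on a time interval independent of $\e$ and converge to the solution of
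\begin{equation}\label{intro}
\begin{gathered}
\partial_tS+\dive q_1=0,\qquad -\partial_tS+\dive q_2=0,\\
q_i=\sum_{j=1}^2K^{ij}(S)(f_j-\nabla p_j),\qquad p_2-p_1=p_c(S).
\end{gathered}
\end{equation}
In this system $S$ is the volume fraction of the first fluid, the $6\times6$ matrix $(K^{ij})$ is symmetric and positive definite, and $p_c$ is strictly decreasing. The structural hypothesis is that the cell has a family of stable equilibrium interfaces separating two connected phases. Contact lines and changes of topology are not covered.

Systems of the form \eqref{intro} have been obtained formally by volume averaging \cite{Whi} and by two-scale expansions \cite{Aur,Bou}; see \cite{DR,MK} for phase-field versions. The cell problems below are those of this literature. Rigorous work has concerned thin domains \cite{MP}, free surfaces and fronts with periodic fine structure \cite{S00,S05}, and diffuse-interface models whose limit still contains a Cahn--Hilliard equation \cite{BM,LPW}. We know of no earlier rigorous derivation of \eqref{intro} from a free interface that runs through a three-dimensional pore space.

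Our starting point is the approach of Eden and Muntean \cite{EM} to phase transformations. They encode the microscopic interfaces by a height function, pass to the periodic geometry by a Hanzawa transformation \cite{Han,PS}, and control the height on an $\e$-independent time interval. Their limit coefficients are functions of one internal variable. Related results treat Stokes flow in a prescribed moving geometry \cite{WP}, reacting spherical grains \cite{GP,GPPW} and, recently, membranes that change shape under osmotic pressure \cite{Eden}. In these works the interfaces move with a speed of order $\e$, and for the free ones this is built into a kinetic law. The present problem differs in three respects.

\begin{itemize}
\item \textbf{The interface is carried by the fluid.} The velocity is of order one and could move the interface across a pore in a time of order $\e$. That the normal velocity becomes small has to be proved.
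\item \textbf{The shape is unconstrained.} The interface is a connected, unbounded surface in the typical case, and the height varies freely on it. A one-parameter family of shapes appears only in the limit.
\item \textbf{The result holds for the whole lifespan of the limit.} Neither the time, the forces nor the variation of the saturation has to be small, and we obtain a rate in the maximum norm.
\end{itemize}

We use approximate solutions of high order together with a sharp linear stability estimate. This scheme is known from hydrodynamic limits \cite{Caf} and sharp-interface limits \cite{ABC}. The main new step is the stability estimate. If the height is measured in units of volume and the velocity is pulled back by the Piola transformation, the capillary pressure acts on a fixed space of test functions. All remaining terms of the linearization then carry a factor $\e$ and can be played against the viscous dissipation.

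Section~\ref{sec:setting} introduces the model, the transformation and some results on the Stokes system. Section~\ref{sec:ass} contains the assumptions and the notion of solution. In Section~\ref{sec:analysis} we construct an exact solution near any sufficiently accurate approximate one (Theorem~\ref{thm:exist}). In Section~\ref{sec:hom} we build the approximate solutions and prove the main result (Theorem~\ref{thm:main}). Section~\ref{sec:disc} discusses its scope.

\section{Setting and preliminaries}\label{sec:setting}

Let $\T=\R^3/\Z^3$ and $\e=1/n$ with $n\in\mathbb N$. The pore space is $\e D$, where $D\subsetneq\R^3$ is open and $\Z^3$-periodic with smooth boundary. A smooth periodic surface $\Gamma\subset D$, closed in $\R^3$, divides $D$ into two periodic open sets $D_1$ and $D_2$. We assume that both are connected in $\R^3$, and we let the normal $\nu$ of $\Gamma$ point from $D_1$ into $D_2$. For example, the solid may be a smooth cubic scaffold, $D_1$ a layer coating it, and $D_2$ the remaining space.

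At time $t$, fluid $i$ occupies $\Omega_{\e,i}(t)\subset\T$. The interface $\Gamma_\e(t)$ has normal $\nu_\e$, normal velocity $V_\e$ and curvature $\cH_\e=\dive_{\Gamma_\e}\nu_\e$. We write $\jump{\cdot}$ for the trace from phase 2 minus the trace from phase 1, and $e(u)=\sym\nabla u$. With the stress $\mathcal T_\e=2\e^2\mu_ie(u_\e)-p_\e I$, the problem is
\begin{subequations}\label{micro}
\begin{alignat}{2}
-\dive\mathcal T_\e=f_i,\qquad\dive u_\e&=0&\qquad&\text{in }\Omega_{\e,i}(t),\\
u_\e&=0&&\text{on }\e\partial D,\\
\jump{u_\e}=0,\qquad\jump{\mathcal T_\e}\nu_\e&=\big(\e\sigma\cH_\e+\Pi(x/\e)\big)\nu_\e&&\text{on }\Gamma_\e(t),\\
V_\e&=u_\e\cdot\nu_\e&&\text{on }\Gamma_\e(t).\label{micro:kin}
\end{alignat}
\end{subequations}
The forces $f_i$ may include gravity and an imposed mean pressure gradient. The potential $\Pi$ describes the attraction of fluid 1 by the solid, as in the augmented Young--Laplace equation for wetting films \cite{TOD}. The powers of $\e$ make both the velocity and the capillary pressure of order one.

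We mostly work in the variables $y=x/\e$ and $\tau=t/\e^2$, with the velocity $\e u_\e$. Then $\e$ disappears from \eqref{micro}, except that the force is $\e f_i(\e^2\tau,\e y)$, the period is $n$, and the time interval is $I_\e=(0,T/\e^2)$.

Quotients by $n\Z^3$ are denoted by $D^n$, $\Gamma^n$, and so on, and by $D^\#$, $\Gamma^\#$ if $n=1$. Sobolev norms are defined through a periodic atlas and are not normalized by the volume. Embedding, trace, product and interpolation inequalities therefore hold with constants independent of $n$. We write $\|\cdot\|_s$ for the norm of $H^s(\Gamma^n)$ and $\langle\cdot,\cdot\rangle$ for the $L^2(\Gamma^n)$ pairing. The subscript ``pw'' refers to regularity in each of the two phases. Constants $c,C>0$ never depend on $\e$. The letter $\kappa$ denotes an exponent that may increase from line to line but depends neither on $\e$ nor on the order of approximation.

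\subsection{Coordinate transform}

Fix a smooth diffeomorphism $\Lambda$ from $\Gamma\times(-a^*,a^*)$ onto a neighbourhood $U\subset D$ of $\Gamma$. We require that $\Lambda(\gamma,0)=\gamma$, that $\Lambda(\gamma+k,s)=\Lambda(\gamma,s)+k$ for $k\in\Z^3$, that $s>0$ corresponds to $D_2$, and that $\Lambda$ carries $dA\,ds$ to Lebesgue measure. Normal coordinates have these properties once the distance is replaced by the volume swept out per unit area.

A height function $h$ defines the surface $\Gamma_h=\{\Lambda(\gamma,h(\gamma)):\gamma\in\Gamma\}$. Since $\Lambda$ preserves volume, the $L^2(\Gamma)$ gradient of the energy
\[
\sigma|\Gamma_h|+\int_\Gamma\int_0^{h(\gamma)}\Pi(\Lambda(\gamma,s))\,ds\,dA
\]
is
\[
\cK(h)=(\sigma\cH_{\Gamma_h}+\Pi)\circ\Lambda(\cdot,h).
\]
The energy density is strictly convex in $\nabla_\Gamma h$. Hence $J_h=D\cK(h)$ is a symmetric operator of the form $-\dive_\Gamma(\alpha\nabla_\Gamma\,\cdot)+\alpha_0$ with $\alpha$ positive definite.

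Given $b<a^*$, choose $\chi\in C_c^\infty(-a^*,a^*)$ with $0\le\chi\le1$, $\chi=1$ near $0$ and $b|\chi'|<1$. Let $\hat h$ be an extension of $h$ to $U$ with $|\hat h|\le b$ and with small derivative in $s$. The Hanzawa transformation is
\begin{equation}\label{hanzawa}
\Phi(y)=\Lambda\big(\gamma,s+\chi(s)\hat h(y)\big)\quad\text{for }y=\Lambda(\gamma,s),\qquad\Phi(y)=y\quad\text{for }y\notin U.
\end{equation}
It is strictly increasing along each ray, so it is a diffeomorphism of $D$, and it maps $\Gamma$ onto $\Gamma_h$. We put
\[
G=\nabla\Phi,\qquad j=\det G,\qquad N=(\cof G)\nu.
\]
We call $\Phi$ \emph{regular} if $G$, $G^{-1}$ and each of their derivatives are bounded independently of $\e$.

We write the pulled-back velocity as $j^{-1}Gw$. This Piola transformation preserves divergence-free fields and fluxes through surfaces. With
\[
\Sigma(w)=2\mu_i\sym\big(\nabla(j^{-1}Gw)G^{-1}\big)\cof G,
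\]
problem \eqref{micro} becomes
\begin{subequations}\label{fixed}
\begin{alignat}{2}
-\dive\Sigma(w)+(\cof G)\nabla p=\e jf_i(\e^2\tau,\e\Phi),\qquad\dive w&=0&\quad&\text{in }D_i^n,\label{fixed:a}\\
\jump{\Sigma(w)}\nu&=\big(\cK(h)+\jump p\big)N&&\text{on }\Gamma^n,\label{fixed:b}\\
\partial_\tau h&=w\cdot\nu&&\text{on }\Gamma^n.\label{fixed:c}
\end{alignat}
\end{subequations}
Here and in all similar systems, $w$ is continuous across $\Gamma$ and vanishes on $\partial D$. The flux $w\cdot\nu$ does not depend on the extension $\hat h$. The associated space and bilinear form are
\[
\cW=\{\varphi\in H_0^1(D^n)^3:\dive\varphi=0\},\qquad
\fa_\Phi(w,\varphi)=\int_{D^n}\Sigma(w):\nabla(j^{-1}G\varphi).
\]
Fields in $\cW$, extended by zero, vanish on the solid part of every cell. By the inequalities of Korn and Poincar\'e, $\fa_\Phi$ is therefore coercive on $\cW$, uniformly in $n$ for regular $\Phi$.

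\subsection{Auxiliary results}

We use three classical facts.
\begin{itemize}
\item \emph{Bogovskii's lemma} \cite{Gal}. On a bounded Lipschitz domain, every $g\in L^2$ of mean zero is the divergence of an $H^1_0$ field of norm at most $C\|g\|_{L^2}$.
\item \emph{Lions' theorem} \cite{LM}. Let $V\subset H\subset V'$ be a Hilbert triple and let $A(\tau)\colon V\to V'$ be bounded, measurable and satisfy G\aa rding's inequality. Then $\eta'+A\eta=g\in L^2(V')$, $\eta(0)\in H$, has a unique solution in $L^2(V)\cap H^1(V')$.
\item \emph{Local regularity} \cite{ADN,PS}. Consider the Stokes system near a smooth surface, with a Dirichlet condition or with continuous velocity and prescribed stress jump. For $l\ge2$, the piecewise $H^l\times H^{l-1}$ norm of the solution in a ball is bounded by its $H^1\times L^2$ norm and the corresponding norms of the data in a larger ball. The constant depends only on $l$, the viscosities, the radii and bounds for the surface.
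\end{itemize}

\begin{lemma}[Transmission problem]\label{lem:stokes}
Let $\Phi$ be regular and $l\ge2$. The operator
\[
\mathcal S_\Phi(w,p)=\big(-\dive\Sigma(w)+(\cof G)\nabla p,\ \dive w,\ \jump{\Sigma(w)}\nu-\jump pN\big)
\]
is an isomorphism from $\mathcal X^l=\{(w,p)\in(H^1_0\cap H^l_\pw)\times H^{l-1}_\pw:\int p=0\}$ onto
\[
\mathcal Y^l=H^{l-2}_\pw\times\Big\{g\in H^{l-1}_\pw:\int g=0\Big\}\times H^{l-3/2}(\Gamma^n),
\]
and $\|\mathcal S_\Phi^{-1}\|\le C_l\,\e^{-\kappa}$.
\end{lemma}

\begin{proof}
Cover $D^n$ by $O(n^3)$ translates of finitely many bounded Lipschitz domains. Their overlap graph is connected. Split a mean-free $g$ by a partition of unity, and pass the integrals of the pieces along a spanning tree, using bump functions in the overlaps. Each edge carries at most $\|g\|_{L^1}\le Cn^{3/2}\|g\|_{L^2}$. Applying Bogovskii's lemma to each piece solves $\dive w=g$ in $H_0^1(D^n)$ with a constant $Cn^3$. Together with the coercivity of $\fa_\Phi$, this gives a unique weak solution with a polynomial bound in $H^1\times L^2$. The local estimates have the same constant in every cell, and summing them completes the proof.
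\end{proof}

Fix finitely many smooth periodic vector fields $X$ that vanish near $\partial D$, are tangent to $\Gamma$ and span its tangent planes. We write $Z$ for a product of $|Z|$ such fields, acting as a differential operator on $\Gamma$.

\begin{lemma}[Prescribed normal velocity]\label{lem:cell}
Let $n=1$ and let $\Phi$ be smooth. Let $F,g$ be piecewise smooth, let $B,V$ be smooth on $\Gamma^\#$, and assume $\int_{D_1^\#}g=\int_{\Gamma^\#}V=-\int_{D_2^\#}g$. Then
\[
-\dive\Sigma(w)+(\cof G)\nabla p=F,\qquad\dive w=g,\qquad\jump{\Sigma(w)}\nu-\vartheta N=B,\qquad w\cdot\nu=V
\]
has a unique piecewise smooth solution $(w,p,\vartheta)$ with $p$ of mean zero in each phase. It depends smoothly on any parameters on which $\Phi$ and the data depend smoothly.
\end{lemma}

\begin{proof}
Solving a Dirichlet problem in each phase reduces the matter to $g=V=0$. The Lax--Milgram lemma in $\cW_0=\{\varphi\in\cW:\varphi\cdot\nu=0\text{ on }\Gamma\}$ gives $w$, and de Rham's theorem gives $p$ in each phase. The flows of the fields $X$ act on $\cW_0$ by Piola transformations. Difference quotients along these flows show that all tangential derivatives of $w$ lie in $H^1$. So $w|_\Gamma$ is smooth, and Dirichlet regularity applies in each phase. Every tangential field on $\Gamma$ is the trace of an element of $\cW_0$. Hence $\jump{\Sigma(w)}\nu-B$ is parallel to $N$, which defines $\vartheta$. The problem is an isomorphism between fixed Sobolev spaces of any order, and this gives the smooth dependence.
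\end{proof}

For $\zeta\in H^{-1/2}(\Gamma^n)$ define $w_\zeta\in\cW$ and the \emph{mobility operator} $M$ by
\[
\fa_\Phi(w_\zeta,\varphi)=\langle\zeta,\varphi\cdot\nu\rangle\quad(\varphi\in\cW),\qquad M\zeta=w_\zeta\cdot\nu .
\]
Thus $\langle\zeta,M\zeta\rangle=\fa_\Phi(w_\zeta,w_\zeta)$.

\begin{lemma}[Mobility estimates]\label{lem:mob}
Let $\Phi$ be regular and let $J=J_h$ satisfy $\langle J\eta,\eta\rangle\ge c\|\eta\|_1^2$. For an integer $l\ge0$ put $(\eta,\eta')_l=\sum_{|Z|\le l}\langle JZ\eta,Z\eta'\rangle$, a scalar product equivalent to that of $H^{l+1}$. The following estimates hold uniformly in $n$.
\begin{itemize}
\item[(i)] $\|\eta\|_{3/2}\le C(\|w_{J\eta}\|_{H^1}+\|\eta\|_1)$.
\item[(ii)] If $r\in\cW$ satisfies $\fa_\Phi(r,\varphi)=\int(c_0\cdot\varphi+c_1:\nabla\varphi)$ on $\cW$, then $\|r\cdot\nu\|_{l+1/2}\le C\|(c_0,c_1)\|_{H^l_\pw}$.
\item[(iii)] $\|MJ\eta\|_{l+1/2}\le C\|\eta\|_{l+3/2}$ and $(MJ\eta,\eta)_l\ge c\|\eta\|_{l+3/2}^2-C\|\eta\|_1^2$.
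\end{itemize}
\end{lemma}

\begin{proof}
(i) Take a periodic partition of unity $(\theta_k)$ on $\Gamma$, subordinate to small balls $B_k\subset D$ that $\Gamma$ cuts into two Lipschitz halves. Take also bump functions $\beta_k$ on $\Gamma\cap B_k$ with integral one. For $\xi\in H^{1/2}$, the function $\theta_k\xi-(\int\theta_k\xi)\beta_k$ has integral zero. By Bogovskii's lemma in the two halves, it is the normal trace of a divergence-free field in $H_0^1(B_k)$. The sum $\varphi\in\cW$ of these fields satisfies $\|\varphi\|_{H^1}+\|\xi-\varphi\cdot\nu\|_1\le C\|\xi\|_{1/2}$. Therefore
\[
\|\zeta\|_{-1/2}\le C(\|w_\zeta\|_{H^1}+\|\zeta\|_{-1}).
\]
Now put $\zeta=J\eta$ and use the elliptic estimate $\|\eta\|_{3/2}\le C(\|J\eta\|_{-1/2}+\|\eta\|_1)$.

(ii) and (iii). By density we may assume smooth data. Let $w\in\cW$ solve
\[
\fa_\Phi(w,\varphi)=\langle\zeta,\varphi\cdot\nu\rangle+\ell(\varphi),\qquad\ell(\varphi)=\int(c_0\cdot\varphi+c_1:\nabla\varphi).
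\]
It is piecewise smooth by Lemma~\ref{lem:stokes}. The Lie derivative
\[
\cL\varphi=(X\cdot\nabla)\varphi-(\varphi\cdot\nabla)X+(\dive X)\varphi
\]
maps piecewise smooth elements of $\cW$ into $\cW$, and $(\cL\varphi)\cdot\nu=\dive_\Gamma(X\,\varphi\cdot\nu)$. As $X$ is tangent to $\Gamma$, integration by parts along $X$ produces no interface terms. Hence
\[
\fa_\Phi(\cL w,\varphi)+\fa_\Phi(w,\cL\varphi)=\fa'(w,\varphi),
\]
where $\fa'$ is again a first-order form with piecewise smooth, uniformly bounded coefficients. Likewise $\ell(\cL\varphi)$ has the same form as $\ell(\varphi)$, with one more derivative on $(c_0,c_1)$. Testing with $-\cL\varphi$ gives
\[
\fa_\Phi(\cL w,\varphi)=\langle X\zeta,\varphi\cdot\nu\rangle+\fa'(w,\varphi)-\ell(\cL\varphi).
\]
We iterate this, writing $\cL_Z$ for the product of Lie derivatives corresponding to $Z$. For $|Z|\le l$ we get
\[
\|\cL_Zw-w_{Z\zeta}\|_{H^1}\le C\sum_{|Z'|<|Z|}\|\cL_{Z'}w\|_{H^1}+C\|(c_0,c_1)\|_{H^l_\pw}.
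\]
Moreover, $(\cL_Zw)\cdot\nu$ equals $Z(w\cdot\nu)$ plus lower derivatives of $w\cdot\nu$. Induction on $|Z|$ now yields (ii), the bound $\|M\zeta\|_{l+1/2}\le C\|\zeta\|_{l-1/2}$, and $\|ZM\zeta-MZ\zeta\|_{1/2}\le C\|\zeta\|_{l-3/2}$. The commutator $[Z,J]$ has order at most $l+1$, so
\[
\|ZMJ\eta-MJZ\eta\|_{1/2}\le C\|\eta\|_{l+1/2}.
\]
Consequently
\[
(MJ\eta,\eta)_l\ge c\sum_{|Z|\le l}\|w_{JZ\eta}\|_{H^1}^2-C\|\eta\|_{l+3/2}\|\eta\|_{l+1/2}.
\]
We apply (i) to each $Z\eta$ and interpolate.
\end{proof}

\section{Assumptions and weak formulation}\label{sec:ass}

Besides the geometric hypotheses of Section~\ref{sec:setting}, we assume the following.
\begin{enumerate}
\item[\textbf{(A1)}] The constants $\mu_1,\mu_2,\sigma$ are positive, $\Pi\in C^\infty(D)$ is periodic, and $f_i\in C^\infty([0,\infty)\times\T)^3$.
\item[\textbf{(A2)}] There are an open interval $\mathcal I$ and a smooth function $h^*\colon\mathcal I\times\Gamma^\#\to(-a^*,a^*)$ such that, for each $P\in\mathcal I$, we have $\cK(h^*(P))=P$ and $J_{h^*(P)}$ is positive definite on $H^1(\Gamma^\#)$.
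\item[\textbf{(A3)}] For some $P^\ini\in C^\infty(\T;\mathcal I)$ and $h^\ini\in C^\infty(\T\times\Gamma^\#)$, the initial height is
\[
h(0,\gamma)=h^*(P^\ini(\e\gamma),\gamma)+\e h^\ini(\e\gamma,\gamma).
\]
\end{enumerate}
Assumption (A2) involves a single periodicity cell. By the implicit function theorem it holds as soon as there is one stable equilibrium. Assumption (A3) says that each pore starts within $O(\e)$ of a capillary equilibrium. It includes the exactly periodic equilibria.

\begin{remark}[The stability assumption]
In terms of the normal displacement $V$ and the second fundamental form $\mathrm{II}$, the quadratic form of $J$ at an equilibrium is
\[
\int\sigma|\nabla V|^2+(\partial_\nu\Pi-\sigma|\mathrm{II}|^2)V^2.
\]
Taking $V=1$ shows that (A2) fails for $\Pi=0$. This is why the wall potential is part of the model.

For an example, let $\partial D$ be connected, let $\delta$ be the distance to the solid, and let $\Pi=\phi(\delta)$ near $\Gamma$ with $\phi'>0$. The van der Waals potential $\phi=-A\delta^{-3}$ is of this type. Take $\Gamma=\{\delta=\delta_0\}$ inside a tubular neighbourhood of $\partial D$. A normal graph $z$ over $\Gamma$ is an equilibrium with $P=\phi(\delta_0)$ if
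\[
(\phi'(\delta_0)-\sigma\Delta_\Gamma)z=-\sigma\big(\cH(z)+\Delta_\Gamma z\big)-\big(\phi(\delta_0+z)-\phi(\delta_0)-\phi'(\delta_0)z\big).
\]
The inverse of the operator on the left is bounded from $H^4$ into the space normed by $\|z\|_4+\sigma\|z\|_6$, uniformly in $\sigma\le1$. On a ball of radius $C\sigma$ in that space, the right-hand side has size and Lipschitz constant $O(\sigma)$. For small $\sigma$ there is thus a solution with $\|z\|_{C^2}\le C\sigma$. It is smooth by elliptic regularity and stable by the formula above. So (A2) holds, with $\sigma$ fixed independently of $\e$.
\end{remark}

\begin{definition}[Solution]\label{def:sol}
A solution of \eqref{micro} on $[0,T]$ is a function
\[
h\in C(\overline{I_\e};H^{7/2}(\Gamma^n))\cap C^1(\overline{I_\e};H^{5/2}(\Gamma^n))
\]
with $|h|<a^*$ and the initial value in (A3), such that $\Gamma_\e(t)=\e\Gamma_{h(t/\e^2)}$ satisfies \eqref{micro:kin}. Here $(u_\e,p_\e)$ is the solution of the Stokes problem for this interface.
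\end{definition}

We test \eqref{fixed:a} with $j^{-1}G\varphi$ and use $N\cdot j^{-1}G\varphi=\varphi\cdot\nu$. This shows that $h$ is a solution exactly when $\partial_\tau h=w\cdot\nu$, where $w\in\cW$ satisfies
\begin{equation}\label{weak}
\fa_\Phi(w,\varphi)+\langle\cK(h),\varphi\cdot\nu\rangle=\e\sum_i\int_{D_i^n}f_i(\e^2\tau,\e\Phi)\cdot G\varphi\qquad(\varphi\in\cW).
\end{equation}
Neither the space $\cW$ nor the pairing in the capillary term depends on $h$.

\section{Analysis of the $\e$-problem}\label{sec:analysis}

We construct the solution as a perturbation of an approximate one. The argument has three steps.
\begin{itemize}
\item[(i)] The interface velocity is a smooth function of the height, with bounds that are polynomial in $1/\e$.
\item[(ii)] The linearized flow grows only at the rate $\e^2$ in $\tau$. Its solution operator on $I_\e$ is therefore polynomially bounded as well.
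\item[(iii)] If the residual is a high power of $\e$, the contraction mapping principle applies on all of $I_\e$.
\end{itemize}

\begin{definition}[Approximate solution]\label{def:app}
An approximate solution of order $m$ is a family of smooth functions $\hat h^a$ on $\overline{I_\e}\times U^n$ with the following properties. Each derivative of $\hat h^a$ is bounded uniformly in $\e$ near the support of $\chi$, we have $|\hat h^a|\le b-c$ and $|\partial_s\hat h^a|\le C\e$ there, and $h^a=\hat h^a|_\Gamma$ has the initial value in (A3). Let $\Phi^a$ be the corresponding regular transformation and let $(w^a,p^a)$ solve \eqref{fixed:a}--\eqref{fixed:b} for it. With
\[
J=J_{h^a},\qquad\rho=w^a\cdot\nu-\partial_\tau h^a,\qquad\beta(\tau)=\e^2+\e e^{-c\tau},
\]
we require
\begin{gather}
\|w^a\|_{C^3_\pw}\le C\e,\qquad\|\partial_\tau h^a\|_{C^2}\le C\beta,\qquad\langle J\eta,\eta\rangle\ge c\|\eta\|_1^2\quad(\eta\in H^1(\Gamma^n)),\label{app1}\\
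\|\rho\|_{H^1(I_\e;H^{5/2})}+\|\rho(0)\|_3\le C\e^m.\label{app2}
\end{gather}
\end{definition}

Throughout this section such a family is given and $\e$ is small.

\subsection{The equation for the height}

Using the atlas, choose a linear extension operator $\mathcal E$ from $\Gamma^n$ to $D^n$ with
\[
\|\mathcal E\eta\|_{H^{l+2}}\le C_l\|\eta\|_{l+3/2}\qquad(l\ge0).
\]
For small $\eta\in H^{7/2}$, let $\Phi[\eta]$ be the transformation generated by $\hat h^a+\mathcal E\eta$. Let $(w[\eta],p[\eta])$ solve \eqref{fixed:a}--\eqref{fixed:b} for $\Phi[\eta]$ and $h=h^a+\eta$, and put $\mathcal F(\tau,\eta)=w[\eta]\cdot\nu$.

\begin{lemma}\label{lem:smooth}
On $\{\|\eta\|_{7/2}\le\e^\kappa\}$, the maps $(\tau,\eta)\mapsto(w[\eta],p[\eta])\in\mathcal X^3$ and $\mathcal F\in H^{5/2}$ are smooth. Their derivatives up to order three are bounded by $C\e^{-\kappa}$.
\end{lemma}

\begin{proof}
The spaces $H^2_\pw$, $H^3_\pw$, $H^4(D^n)$, $H^{3/2}(\Gamma^n)$ and $H^{5/2}(\Gamma^n)$ are algebras, and $H^2_\pw$ multiplies $H^1_\pw$. Hence $G\in H^3$ and $\cK(h^a+\eta)\in H^{3/2}$ depend smoothly on $(\tau,\eta)$. So do the operator $\mathcal S_{\Phi[\eta]}\colon\mathcal X^3\to\mathcal Y^3$ and the data in $\mathcal Y^3$. On a ball of fixed small radius their derivatives are bounded by a power of the volume $n^3$. Lemma~\ref{lem:stokes} and a Neumann series give $\|\mathcal S_{\Phi[\eta]}^{-1}\|\le C\e^{-\kappa}$ on a ball of radius $\e^\kappa$. It remains to differentiate the inverse.
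\end{proof}

Put $A(\tau)=-D_\eta\mathcal F(\tau,0)$ and $\mathcal N(\tau,\eta)=\mathcal F(\tau,\eta)-\mathcal F(\tau,0)+A(\tau)\eta$. Then $h^a+\eta$ is a solution if and only if
\begin{equation}\label{eq:eta}
\partial_\tau\eta+A\eta=\rho+\mathcal N(\tau,\eta),\qquad\eta(0)=0.
\end{equation}

\subsection{Estimates for the linearized problem}

\begin{lemma}[Stability]\label{lem:stab}
For $\eta\in H^{7/2}(\Gamma^n)$ and all $\tau\in I_\e$,
\[
\langle J\eta,A\eta\rangle\ge-C\e^2\|\eta\|_1^2,\qquad(A\eta,\eta)_2\ge c\|\eta\|_{7/2}^2-C\|\eta\|_1^2 .
\]
\end{lemma}

\begin{proof}
We differentiate \eqref{weak} at $\eta=0$ in the direction $\eta$. The derivative $\dot w\in\cW$ of the velocity satisfies
\[
\fa_{\Phi^a}(\dot w,\varphi)+\langle J\eta,\varphi\cdot\nu\rangle=\int(c_0\cdot\varphi+c_1:\nabla\varphi).
\]
The right-hand side collects the derivatives of the force term and of $-\fa_\Phi(w^a,\varphi)$ with respect to $\Phi$. Thus $c_0$ and $c_1$ are linear in $\mathcal E\eta$ and its first two derivatives, and every coefficient contains a factor $\e$, $w^a$ or $\nabla w^a$. By \eqref{app1},
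\[
\|(c_0,c_1)\|_{H^l_\pw}\le C\e\|\eta\|_{l+3/2}\qquad(l=0,2).
\]
With $r$ as in Lemma~\ref{lem:mob}(ii), we have $\dot w=-w_{J\eta}+r$, and so
\[
A\eta=MJ\eta-r\cdot\nu,\qquad\|r\|_{H^1}\le C\e\|\eta\|_{3/2},\qquad\|r\cdot\nu\|_{5/2}\le C\e\|\eta\|_{7/2}.
\]
The second claim now follows from Lemma~\ref{lem:mob}(iii).

For the first claim we use that $r$ belongs to $\cW$ and is therefore a test function for $w_{J\eta}$:
\[
\langle J\eta,A\eta\rangle=\fa_{\Phi^a}(w_{J\eta},w_{J\eta})-\fa_{\Phi^a}(w_{J\eta},r)\ge c\|w_{J\eta}\|_{H^1}^2-C\e^2\|\eta\|_{3/2}^2 .
\]
Lemma~\ref{lem:mob}(i) bounds the last term by $C\e^2(\|w_{J\eta}\|_{H^1}^2+\|\eta\|_1^2)$, and the first part is absorbed.
\end{proof}

\begin{lemma}[Linear problem]\label{lem:lin}
For $g\in L^2(I_\e;H^{5/2})$ and $\eta(0)\in H^3$, the equation $\partial_\tau\eta+A\eta=g$ has a unique solution in $L^2(I_\e;H^{7/2})\cap H^1(I_\e;H^{5/2})$, and
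\begin{equation}\label{lin1}
\|\eta\|_{L^2(I_\e;H^{7/2})}\le C\e^{-2}\big(\|g\|_{L^2(I_\e;H^{5/2})}+\|\eta(0)\|_3\big).
\end{equation}
The same holds on initial subintervals of $I_\e$. If $\eta(0)=0$, $g\in H^1(I_\e;H^{5/2})$ and $g(0)\in H^3$, then
\begin{equation}\label{lin2}
\|\eta\|_{H^1(I_\e;H^{7/2})}\le C\e^{-\kappa}\big(\|g\|_{H^1(I_\e;H^{5/2})}+\|g(0)\|_3\big).
\end{equation}
\end{lemma}

\begin{proof}
On short intervals we may freeze the time in the scalar product $(\cdot,\cdot)_2$ without losing G\aa rding's inequality. Lions' theorem in $H^{7/2}\subset H^3\subset H^{5/2}$ then gives existence and uniqueness.

By \eqref{app1}, the coefficients of $\partial_\tau J$ are $O(\beta)$. Lemma~\ref{lem:stab} and $\beta\ge\e^2$ give
\[
\frac d{d\tau}\langle J\eta,\eta\rangle\le C\beta\langle J\eta,\eta\rangle+C\e^{-2}\|g\|_1^2 .
\]
Since $\int_{I_\e}\beta\le C$, Gronwall's lemma yields $\sup_\tau\|\eta\|_1^2\le C\|\eta(0)\|_1^2+C\e^{-2}\int_{I_\e}\|g\|_1^2$. The second inequality of Lemma~\ref{lem:stab} and interpolation give
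\[
\frac d{d\tau}(\eta,\eta)_2+c\|\eta\|_{7/2}^2\le C\|\eta\|_1^2+C\|g\|_{5/2}^2 .
\]
Integration over $I_\e$, whose length is $T\e^{-2}$, proves \eqref{lin1}.

For \eqref{lin2}, let $\xi$ solve the equation with right-hand side $\partial_\tau g-(\partial_\tau A)\eta$ and initial value $g(0)$. The difference $d=\int_0^\tau\xi-\eta$ satisfies $\partial_\tau d+Ad=\int_0^\tau(\partial_\tau A)d$ and $d(0)=0$. By \eqref{lin1} and Gronwall's lemma it vanishes, so $\xi=\partial_\tau\eta$. Now apply \eqref{lin1} to $\xi$ and use $\|\partial_\tau A\|_{H^{7/2}\to H^{5/2}}\le C\e^{-\kappa}$ from Lemma~\ref{lem:smooth}.
\end{proof}

\subsection{Fixed-point argument}

\begin{theorem}[Existence for the free boundary problem]\label{thm:exist}
There is $\kappa$ with the following property. If an approximate solution of order $m\ge2\kappa+1$ exists, then for small $\e$ problem \eqref{micro} has a unique solution $h$ on $[0,T]$, and
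\[
\sup_{\tau\in I_\e}\big(\|h-h^a\|_{7/2}+\|(w-w^a,p-p^a)\|_{\mathcal X^3}\big)\le C\e^{m-2\kappa}.
\]
\end{theorem}

\begin{proof}
Let $\mathbb E=\{\eta\in H^1(I_\e;H^{7/2}):\eta(0)=0\}$. On this space $\sup_\tau\|\eta\|_{7/2}\le\|\eta\|_{\mathbb E}$. For $\eta\in\mathbb E$ with $\|\eta\|_{\mathbb E}\le\e^\kappa$, let $\Psi(\eta)$ be the solution of the linear problem with $g=\rho+\mathcal N(\cdot,\eta)$ and initial value zero. Note that $g(0)=\rho(0)$.

The map $\mathcal N$ vanishes to second order at $\eta=0$. Lemma~\ref{lem:smooth}, the chain rule in $\tau$, \eqref{lin2} and \eqref{app2} therefore give, with one fixed $\kappa$,
\[
\|\Psi(0)\|_{\mathbb E}\le C\e^{m-\kappa},\qquad
\|\Psi(\eta)-\Psi(\eta')\|_{\mathbb E}\le C\e^{-\kappa}\big(\|\eta\|_{\mathbb E}+\|\eta'\|_{\mathbb E}\big)\|\eta-\eta'\|_{\mathbb E}.
\]
For $m\ge2\kappa+1$ and small $\e$, the map $\Psi$ is a contraction of the ball of radius $2C\e^{m-\kappa}$. Its fixed point solves \eqref{eq:eta}, and the equation shows that $\partial_\tau\eta$ is continuous in $H^{5/2}$. The bounds for $w$ and $p$ follow from Lemma~\ref{lem:smooth}.

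Let $h^a+\eta'$ be another solution, and let $[0,\tau_0]$ be the largest interval on which the two agree. If $\tau_0<T\e^{-2}$, then by continuity $\|\eta'\|_{7/2}\le3C\e^{m-\kappa}$ on a longer interval. On that interval \eqref{lin1} gives
\[
\|\eta-\eta'\|_{L^2(H^{7/2})}\le C\e^{m-2\kappa}\|\eta-\eta'\|_{L^2(H^{7/2})}.
\]
Hence $\eta=\eta'$ there, a contradiction.
\end{proof}

\section{Homogenization}\label{sec:hom}

We first introduce the effective coefficients. For $P\in\mathcal I$, let $Y_1(P)$ and $Y_2(P)$ be the two parts of $D^\#$ separated by $\Gamma_{h^*(P)}$. Put
\[
S(P)=|Y_1(P)|=|D_1^\#|+\int_{\Gamma^\#}h^*(P),\qquad\psi=\partial_Ph^*.
\]
Let $\mathcal V(P)$ be the space of divergence-free fields in $H_0^1(D^\#)^3$ that are tangent to $\Gamma_{h^*(P)}$. For $\xi=(\xi_1,\xi_2)\in\R^3\times\R^3$, define $v[P,\xi]\in\mathcal V(P)$ by
\begin{equation}\label{cellpb}
\sum_i\int_{Y_i(P)}2\mu_ie(v):e(\varphi)=\sum_i\int_{Y_i(P)}\xi_i\cdot\varphi\qquad(\varphi\in\mathcal V(P)).
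\end{equation}
The permeabilities $K^{ij}(P)\in\R^{3\times3}$ are given by
\[
\int_{Y_i(P)}v[P,\xi]=\sum_jK^{ij}(P)\xi_j .
\]
If $\Phi$ is a periodic transformation and $\varphi\in\cW_0$, integration by parts gives $\int_{D_i^\#}(G-I)\varphi=0$. Hence
\begin{equation}\label{meanflux}
\int_{D_i^\#}G\varphi=\int_{D_i^\#}\varphi\qquad(\varphi\in\cW_0),
\end{equation}
so the mean flux of each phase is unchanged by the Piola transformation.

\begin{lemma}[Effective coefficients]\label{lem:coef}
We have $\psi>0$ and $S'>0$. The $6\times6$ matrix $K=(K^{ij})$ is smooth in $P$, symmetric and positive definite.
\end{lemma}

\begin{proof}
Differentiating (A2) gives $J_{h^*}\psi=1$. Testing with the negative part of $\psi$ shows $\psi\ge0$. At a zero of $\psi$ we would have $J_{h^*}\psi\le0$, so $\psi>0$ and $S'=\int\psi>0$.

Smoothness of $K$ follows from Lemma~\ref{lem:cell}. The number $K\xi\cdot\xi'$ is the viscous scalar product of $v[P,\xi]$ and $v[P,\xi']$, so $K$ is symmetric and nonnegative. Suppose $v[P,\xi]=0$. Then $\xi_i$ is orthogonal to all divergence-free fields with compact support in $Y_i(P)$. It is therefore the gradient of a periodic function $\theta$ on that phase. The phase is connected in $\R^3$, so $\xi_i\cdot y-\theta$ is constant. This forces $\xi_i=0$.
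\end{proof}

The last argument also shows that every vector in $\R^3$ is the integral of a divergence-free field with compact support in $D_2^\#$.

The limit problem is to find $p_1,p_2$ on $[0,T]\times\T$, with $\int_\T p_2=0$ and $P=p_1-p_2\in\mathcal I$, such that
\begin{equation}\label{limit}
\partial_tS(P)+\dive q_1=0,\qquad\dive(q_1+q_2)=0,\qquad q_i=\sum_jK^{ij}(P)(f_j-\nabla p_j),
\end{equation}
and $P(0)=P^\ini$.

\begin{lemma}[Solvability of the limit problem]\label{lem:macro}
(i) Let $d_0>0$, $d_1$, $b_i$, $g_i$, $g$ and the symmetric positive definite matrix $K$ be smooth functions on $[0,T]\times\T$. For smooth $P(0)$, the linear system
\[
d_0\partial_tP+d_1P+\dive q_1=g,\qquad\dive(q_1+q_2)=0,\qquad q_i=-\sum_jK^{ij}\nabla p_j+b_iP+g_i,
\]
with $P=p_1-p_2$ and $\int p_2=0$, has a unique smooth solution on $[0,T]$.

(ii) Problem \eqref{limit} has a unique smooth solution for some $T>0$.
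\end{lemma}

\begin{proof}
(i) After the substitution $p_1=P+p_2$, the second equation is uniformly elliptic for $p_2$. It determines $p_2\in H^1$ as a bounded affine function of $P\in H^1$. Testing the first equation with $P$ and the second with $p_2$ gives
\[
\int_\T P\dive q_1=-\sum_i\int_\T q_i\cdot\nabla p_i\ge c\sum_i\|\nabla p_i\|_{L^2}^2-C\|P\|_{L^2}^2-C\sum_i\|g_i\|^2_{L^2}.
\]
Lions' theorem applies. Difference quotients in $x$ solve systems of the same form, which gives regularity in $x$. Regularity in $t$ follows from the equations.

(ii) Apply $\partial_x^\alpha$ with $|\alpha|\le s$, $s\ge4$, and test as in (i). The elliptic equation gives $\|\nabla p_2\|_{H^{s-1}}\le C(1+\|P\|_{H^s})$. Moser's commutator estimate then yields
\[
\frac d{dt}\sum_{|\alpha|\le s}\int_\T S'(P)|\partial^\alpha P|^2+c\sum_i\|\nabla p_i\|_{H^s}^2\le C\big(1+\|P\|_{H^s}^2\big).
\]
The constants depend only on $s$, on $\|P\|_{H^4}$ and on a compact subinterval of $\mathcal I$ containing the range of $P$. The same calculation applies to the iteration in which $S'$ and $K$ are evaluated at the previous iterate and (i) produces the next one. On a time interval determined by the case $s=4$, the iterates are thus bounded in every $H^s$. By the estimate in (i), their differences contract in $L^\infty(L^2)$ for small times. That estimate also gives uniqueness.
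\end{proof}

From now on we fix a smooth solution of \eqref{limit} on some interval $[0,T]$, not necessarily short. We choose $b<a^*$ larger than $\max|h^*(P)|$.

We look for $(h,w,p)$ as functions of $(t,x,y)$, periodic in $y$, to be evaluated at $t=\e^2\tau$ and $x=\e y$. The height is extended by $\hat h(t,x,\Lambda(\gamma,s))=h(t,x,\gamma)$. By the chain rule, \eqref{fixed} turns into the \emph{two-scale system}, in which $\nabla$ is replaced by $\nabla_y+\e\nabla_x$, $\partial_\tau$ by $\e^2\partial_t$, and $f_i(\e^2\tau,\e\Phi)$ by $f_i(t,x+\e(\Phi-y))$. This system depends smoothly on $\e$. We split \eqref{fixed:b} into
\[
\jump{\Sigma(w)}\nu=\vartheta N,\qquad\cK(h)+\jump p=\vartheta,
\]
and insert the formal series
\begin{equation}\label{series}
h=\sum_{k\ge0}\e^kh_k,\qquad p=\sum_{k\ge0}\e^kp^{(k)},\qquad w=\sum_{k\ge1}\e^kw_k,\qquad\vartheta=\sum_{k\ge1}\e^k\vartheta_k.
\end{equation}
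We take $h_0=h^*(P(t,x))$, and $p^{(0)}=p_i(t,x)$ in $D_i$. This solves the equations of order zero. A subscript $0$ on $\Phi,G,j,N,\Sigma,J,\fa$ refers to the periodic geometry $h_0(t,x,\cdot)$.

Each pressure coefficient is written as $p^{(k)}=\tilde p^{(k)}+\bar p^{(k)}$. The first part has mean zero in each phase, and the second equals a function $\bar p^{(k)}_i(t,x)$ in $D_i$. We put $P_k=\bar p_1^{(k)}-\bar p_2^{(k)}$.

\begin{lemma}[Slow expansion]\label{lem:slow}
For any smooth initial values $P_k(0)$, $k\ge1$, there are smooth coefficients in \eqref{series} that solve the two-scale system to all orders. They satisfy
\[
j_0^{-1}G_0w_1=v\big[P,(f_i-\nabla p_i)_i\big]\circ\Phi_0,\qquad h_k=\tilde h_k+\psi P_k .
\]
The function $\tilde h_k$ and all coefficients of index less than $k$ depend only on $P_1(0),\dots,P_{k-1}(0)$.
\end{lemma}

\begin{proof}
With $w_0=0$ and $h_{-1}=0$, the equations of order $k\ge1$ are
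\begin{equation}\label{orderk}
\begin{aligned}
-\dive_y\Sigma_0(w_k)+(\cof G_0)\nabla_y\tilde p^{(k)}&=F_k,&\dive_yw_k&=-\dive_xw_{k-1},\\
\jump{\Sigma_0(w_k)}\nu-\vartheta_kN_0&=B_k,&w_k\cdot\nu&=\partial_th_{k-2},
\end{aligned}
\end{equation}
together with
\[
J_0h_k=\vartheta_k-\jump{\tilde p^{(k)}}+P_k+R_k.
\]
Here $F_k$, $B_k$ and $R_k$ involve only coefficients of lower index. Since $J_0\psi=1$, the last equation gives $h_k=\tilde h_k+\psi P_k$, where $\tilde h_k=J_0^{-1}(\vartheta_k-\jump{\tilde p^{(k)}}+R_k)$.

By Lemma~\ref{lem:cell}, the problem \eqref{orderk} of order $k+1$ is solvable provided that
\begin{equation}\label{compat}
\partial_t\int_{\Gamma^\#}h_{k-1}+\dive_x\int_{D_1^\#}w_k=0,\qquad\dive_x\int_{D^\#}w_k=0.
\end{equation}
The problem of order one needs no condition. Its data are $F_1=j_0f_i-(\cof G_0)\nabla_xp_i$ and $B_1=0$. By \eqref{meanflux}, its weak form in $\cW_0$ is the Piola transform of \eqref{cellpb} with $\xi_i=f_i-\nabla p_i$. This proves the formula for $w_1$ and gives $\int_{D_i^\#}w_1=q_i$. So for $k=1$ the conditions \eqref{compat} are exactly \eqref{limit}.

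Now let $k\ge2$. Suppose that all coefficients of index at most $k-1$ are known except for $\bar p^{(k-1)}$, and that \eqref{compat} holds with $k-1$ in place of $k$. That condition does not involve $\bar p^{(k-1)}$. Hence \eqref{orderk} is solvable for every choice of $\bar p^{(k-1)}$, and we examine how the solution depends on this choice.

Every term in the momentum equation and in $\jump{\Sigma(w)}\nu=\vartheta N$ contains one of the factors $w$, $\vartheta$, $\nabla p$, $\e f_i$. Each of these is $O(\e)$, and its first-order coefficient is already known. Thus $h_{k-1}$ enters $F_k$ and $B_k$ only in products with such a first-order coefficient. It enters linearly, and without $x$-derivatives, since those cost a further power of $\e$. Apart from this, $\bar p^{(k-1)}$ occurs only through its gradient in the pressure term. Therefore
\[
F_k=-(\cof G_0)\nabla_x\bar p^{(k-1)}+F'P_{k-1}+F'',\qquad B_k=B'P_{k-1}+B'',
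\]
with known smooth $F',F'',B',B''$. By linearity of \eqref{orderk},
\[
\int_{D_i^\#}w_k=-\sum_jK^{ij}(P)\nabla\bar p_j^{(k-1)}+b_iP_{k-1}+g_i
\]
with known smooth $b_i$ and $g_i$. Also $\int_{\Gamma^\#}h_{k-1}=S'(P)P_{k-1}+\int_{\Gamma^\#}\tilde h_{k-1}$. So \eqref{compat} is a system of the type in Lemma~\ref{lem:macro}(i), and it determines $\bar p^{(k-1)}$ from $P_{k-1}(0)$. Then $w_k$, $\tilde p^{(k)}$, $\vartheta_k$ and $\tilde h_k$ are determined, and the induction continues.
\end{proof}

The series \eqref{series} does not in general match the initial height, so we add an initial layer. Let $\mathcal D$ be the class of piecewise smooth functions of $(\tau,x,y)$, $\tau\ge0$, each of whose derivatives decays exponentially in $\tau$. In the next lemma all coefficients with subscript $0$, and $\psi$, are taken at $t=0$.

\begin{lemma}[Initial layer]\label{lem:layer}
Let $F,g,B\in\mathcal D$ with $\int_{D^\#}g=0$, and let $h^\circ(x,y)$ be smooth. Then there are a smooth function $Q^\circ(x)$ and $h,w,p,\pi\in\mathcal D$, with $\pi$ independent of $y$, such that $h(0)=h^\circ-\psi Q^\circ$ and
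\begin{equation}\label{layer}
\begin{gathered}
-\dive_y\Sigma_0(w)+(\cof G_0)(\nabla_yp+\nabla_x\pi)=F,\qquad\dive_yw=g,\qquad\dive_x\int_{D^\#}w=0,\\
\jump{\Sigma_0(w)}\nu-(J_0h+\jump p)N_0=B,\qquad\partial_\tau h=w\cdot\nu.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Reduction.} For given $h$ and $\pi$, Lemma~\ref{lem:stokes} with $n=1$ determines $(w,p)$ for each $x$. The contribution of $\pi$ to $\int_{D^\#}w$ is $-\widehat K(x)\nabla_x\pi$, where $\widehat K$ is smooth, and positive definite by the argument of Lemma~\ref{lem:coef}. The constraint on $\int_{D^\#}w$ is thus a uniformly elliptic equation for $\pi$. Eliminating $\pi$ reduces \eqref{layer} to
\[
\partial_\tau h+\mathbf MJ_0h=\tilde g,\qquad\tilde g\in\mathcal D.
\]
Here $\mathbf M\zeta=\mathbf w_\zeta\cdot\nu$, and $\mathbf w_\zeta$ is defined in the space $\mathbf W=\{\varphi\in L^2(\T;\cW):\dive_x\int_{D^\#}\varphi=0\}$ by
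\[
\int_\T\fa_0(\mathbf w_\zeta,\varphi)\,dx=\int_\T\langle\zeta,\varphi\cdot\nu\rangle\,dx\qquad(\varphi\in\mathbf W).
\]
The range of $\mathbf M$ consists of functions of mean zero on $\Gamma^\#$, and $\mathbf M$ annihilates functions of $x$ alone. We put
\[
Q=-\frac1{S'(P^\ini)}\int_\tau^\infty\int_{\Gamma^\#}\tilde g\ \in\mathcal D,\qquad h=\eta+\psi Q.
\]
Since $J_0\psi=1$, the function $\eta$ has to solve $\partial_\tau\eta+\mathbf MJ_0\eta=\tilde g-\psi\partial_\tau Q$, and this right-hand side has mean zero on $\Gamma^\#$. We choose $Q^\circ$ so that $\eta(0)=h^\circ-\psi(Q^\circ+Q(0))$ has mean zero too.

\emph{Coercivity.} Every $\xi\in L^2(\T;H^{1/2})$ of mean zero on $\Gamma^\#$ is the normal trace of some $\varphi\in\mathbf W$ of comparable norm. To see this, lift $\xi$ in each phase by Bogovskii's lemma. Then subtract a divergence-free field supported in $D_2^\#$ to make $\int_{D^\#}\varphi=0$.

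Let $\eta$ have mean zero, let $\zeta=J_0\eta$, and let $\bar\zeta(x)$ be the mean of $\zeta$ on $\Gamma^\#$. By duality, the norm of $\zeta-\bar\zeta$ in $L^2(\T;H^{-1/2})$ is at most $C\|\mathbf w_\zeta\|_{\mathbf W}$. As $\langle J_0\eta,\eta\rangle=\langle\zeta-\bar\zeta,\eta\rangle$, the same bound holds for $\eta$ in $L^2(\T;H^1)$. It then holds for $\bar\zeta$, and finally for $\eta$ in $L^2(\T;H^{3/2})$. Thus
\[
\int_\T\langle J_0\eta,\mathbf MJ_0\eta\rangle\,dx\ge c\|\eta\|^2_{L^2(\T;H^{3/2})}.
\]
Lions' theorem on the mean-free subspace gives a solution $\eta$. The energy estimate gives $e^{c\tau}\eta\in L^2((0,\infty)\times\T;H^{3/2})$ for some $c>0$.

\emph{Regularity.} The space $\mathbf W$ is invariant under translations in $x$, and $\fa_0$ and $J_0$ are smooth in $x$. So $\partial_x^\alpha\eta$ solves the same equation with an additional mean-free source. This source is bounded in $L^2(\T;H^{1/2})$ by lower $x$-derivatives of $\eta$ in $L^2(\T;H^{3/2})$. By induction, using difference quotients, all $\partial_x^\alpha\eta$ satisfy such a weighted estimate, and so do all $\partial_x^\alpha\pi$.

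Now regard $\nabla_x\pi$ as a given force. For fixed $x$ the equation reads $\partial_\tau\eta+MJ_0\eta=g'$, with the mobility $M$ of the cell and a source $g'$ that is smooth in $y$ and decays exponentially. Lemma~\ref{lem:mob}(iii) with $n=1$ and Lions' theorem give, for every $l$,
\[
\frac d{d\tau}(\eta,\eta)_l+c\|\eta\|_{l+3/2}^2\le C\|\eta\|_1^2+C\|g'\|_{l+1/2}^2 .
\]
The same holds inductively for each $\partial_x^\alpha\eta$. Hence all derivatives in $(x,y)$ satisfy weighted estimates. Derivatives in $\tau$ are given by the equation. Sobolev embedding shows $\eta\in\mathcal D$, and Lemma~\ref{lem:stokes} gives the same for $w$ and $p$.
\end{proof}

\begin{lemma}\label{lem:approx}
For every $m$ there is an approximate solution of order $m$ in the sense of Definition~\ref{def:app}.
\end{lemma}

\begin{proof}
\emph{Construction.} To the series \eqref{series} for $h$, $w$ and $p$ we add, respectively,
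\[
\sum_{k\ge1}\e^kh_k^\flat,\qquad\sum_{k\ge1}\e^kw_k^\flat,\qquad\sum_{k\ge1}\e^kp_k^\flat+\sum_{k\ge0}\e^k\pi_k,
\]
with coefficients in $\mathcal D$ and $\pi_k=\pi_k(\tau,x)$. We insert the sums into the two-scale form of \eqref{fixed}, with time derivative $\partial_\tau+\e^2\partial_t$, and subtract the equations for \eqref{series}. In the difference we put $t=\e^2\tau$ and expand in $\e$.

The only layer term of order zero is $\pi_0$. It has no jump and enters only through $\e\nabla_x\pi_0$. The factors $w$, $\nabla p$ and $\cK(h)+\jump p$ are still $O(\e)$. The equations of order $k$ are therefore \eqref{layer} for $(h_k^\flat,w_k^\flat,p_k^\flat,\pi_{k-1})$, with $g=-\dive_xw_{k-1}^\flat$. We impose the constraint on $\int_{D^\#}w_k^\flat$ in order to have $\int_{D^\#}g=0$ at the next step.

The data $F$ and $B$ involve earlier layer terms, slow coefficients of index less than $k$ at $t=0$ with their derivatives, and powers of $\tau$. Each of their terms has a layer factor, so they lie in $\mathcal D$. We apply Lemma~\ref{lem:layer} with $h^\circ=h^\ini-\tilde h_1(0)$ if $k=1$ and $h^\circ=-\tilde h_k(0)$ if $k\ge2$, and we set $P_k(0)=Q^\circ$. By the last statement of Lemma~\ref{lem:slow}, this recursion is well defined. It gives
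\[
h_1(0)+h_1^\flat(0)=h^\ini,\qquad h_k(0)+h_k^\flat(0)=0\quad(k\ge2).
\]

\emph{Residual.} Truncate all series after order $m'$ and evaluate them at $t=\e^2\tau$, $x=\e y$. Call the result $(\hat h^a,\tilde w,\tilde p)$. It has the initial value in (A3) and the bounds on $\hat h^a$ required in Definition~\ref{def:app}.

By Taylor's formula in $\e$, the slow terms leave a residual $O(\e^{m'+1})$ in \eqref{fixed}. The layer terms add $O(\e^{m'+1}(1+\tau)^Ce^{-c\tau})$. The same bounds hold for each derivative. The residual $\dive\tilde w$ has integral zero because $\tilde w\in H_0^1$. We subtract the mean of $\tilde p$ and apply Lemma~\ref{lem:stokes} to $(w^a-\tilde w,p^a-\tilde p)$ and to its $\tau$-derivative. This gives
\begin{equation}\label{wa}
\|(w^a-\tilde w,p^a-\tilde p)\|_{\mathcal X^5}+\|\partial_\tau(w^a-\tilde w)\|_{H^5_\pw}\le C\e^{m'-\kappa}.
\end{equation}
For large $m'$ this implies \eqref{app2} and $\|w^a\|_{C^3_\pw}\le C\e$. The bound on $\partial_\tau h^a$ can be read off from the series.

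\emph{Coercivity of $J$.} Write $J=-\dive_\Gamma(\alpha\nabla_\Gamma\,\cdot)+\alpha_0$ and let $\psi_\e(\gamma)=\psi(P(t,\e\gamma),\gamma)$. Then $\psi_\e\ge c$ by Lemma~\ref{lem:coef}, and $J\psi_\e=1+O(\e)$. The ground state identity
\[
\langle J\eta,\eta\rangle=\int_{\Gamma^n}\psi_\e^2\,\alpha\nabla_\Gamma\frac\eta{\psi_\e}\cdot\nabla_\Gamma\frac\eta{\psi_\e}+\frac{J\psi_\e}{\psi_\e}\,\eta^2
\]
gives $\langle J\eta,\eta\rangle\ge c\|\eta\|_1^2$ on $H^1(\Gamma^n)$, uniformly in $n$.
\end{proof}

We can now state the main result. Let
\[
u_0(t,x,y)=v\big[P(t,x),(f_i-\nabla p_i)_i(t,x)\big](y),
\]
extended by zero to the solid.

\begin{theorem}[Homogenization limit]\label{thm:main}
Assume (A1)--(A3), and let $(p_1,p_2)$ be a smooth solution of \eqref{limit} on $[0,T]$. There are $\e_0,c,C>0$ such that, for $\e=1/n\le\e_0$, the free boundary problem \eqref{micro} has a unique solution $h_\e$ on $[0,T]$. For all $t\in[0,T]$ it satisfies
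\begin{gather*}
\big\|h_\e(t/\e^2,\cdot)-h^*(P(t,\e\,\cdot),\cdot)\big\|_{C^2(\Gamma^n)}\le C\e,\\
\big\|u_\e(t)-u_0(t,\cdot,\cdot/\e)\big\|_{L^\infty}+\sum_i\|p_\e(t)-p_i(t)\|_{L^\infty(\Omega_{\e,i}(t))}\le C\big(\e+e^{-ct/\e^2}\big),
\end{gather*}
for a suitable choice of the additive constant in $p_\e(t)$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:exist} to the approximate solution of Lemma~\ref{lem:approx}, with $m\ge2\kappa+2$ and $m'$ large. This gives existence and uniqueness. By \eqref{wa} and Sobolev embedding, $(h_\e,w,p)$ differs from the truncated series by $O(\e^2)$ in $C^2\times L^\infty\times L^\infty$. The first estimate follows.

We also obtain $\Phi=\Phi_0+O(\e)$ in $C^1$ and, up to a constant in $p$,
\[
\e^{-1}w=w_1+O(\e+e^{-c\tau}),\qquad p=p^{(0)}+O(\e+e^{-c\tau}).
\]
Now $u_\e(t,\e\Phi)=\e^{-1}j^{-1}Gw$, and $j_0^{-1}G_0w_1=u_0(t,x,\Phi_0)$ by Lemma~\ref{lem:slow}. The field $u_0$ is continuous across the interface and piecewise smooth, hence Lipschitz in $(x,y)$. Since $\Phi-\Phi_0$ and $\e\Phi-\e y$ are $O(\e)$, the second estimate follows.
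\end{proof}

By Lemma~\ref{lem:coef}, we may use the volume fraction in place of $P$ as the unknown. This gives the customary form of the model.

\begin{corollary}
Define $p_c$ by $p_c(S(P))=-P$, and regard $K$ as a function of $S$. Then $p_c'<0$, and $(S,p_i,q_i)$ solves \eqref{intro}. For every Lipschitz function $\phi$ on $\T$ and all $t\in[0,T]$,
\begin{align*}
\Big|\int_{\Omega_{\e,1}(t)}\phi-\int_\T S\phi\Big|&\le C\e\|\phi\|_{W^{1,\infty}},\\
\Big|\int_{\Omega_{\e,i}(t)}u_\e\phi-\int_\T q_i\phi\Big|&\le C\big(\e+e^{-ct/\e^2}\big)\|\phi\|_{W^{1,\infty}}.
\end{align*}
\end{corollary}

\begin{proof}
The first statement is a rewriting of \eqref{limit}. For the estimates, split $\T$ into cubes of side $\e$ with corners $z$. By Theorem~\ref{thm:main}, in each cube $\Omega_{\e,i}(t)$ differs from the scaled copy of $Y_i(P(t,z))$ by a set of measure $O(\e^4)$. Also $u_\e$ differs from $u_0(t,z,\cdot/\e)$ by $O(\e+e^{-ct/\e^2})$. What remains are Riemann sums for the two integrals over $\T$.
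\end{proof}

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm:main} justifies the two-phase Darcy model for a stable wetting layer, for as long as the macroscopic solution is smooth and stays on the stable branch. The assumption of local capillary equilibrium, on which the model rests, is imposed only at the initial time and is then propagated by the flow. The limit contains the coupling permeabilities $K^{12}=(K^{21})^T$, which the classical model \cite{MM} omits. As in \cite{EM}, the coefficients depend on one scalar and can be tabulated in advance. Each value requires one Young--Laplace problem and six Stokes problems in the cell.

The hypotheses also mark what remains open. Partial wetting leads to contact lines, where the regularity theory of Section~\ref{sec:setting} is not available. At an end of the stable branch, $J$ may cease to be positive, and the estimate of Lemma~\ref{lem:stab} is lost. One expects snap-off, trapping and hysteresis there, and our result says nothing about them. Finally, we have used periodic boundary conditions and smooth, locally periodic initial interfaces. Bounded domains would require boundary layers to all orders, and random pore geometries would require a replacement for the expansion.

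\end{document}
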